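\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Large data radiation damping]{Large data radiation damping for the 3d cubic Klein--Gordon equation with a shallow well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Klein--Gordon equation on $\R^3$ with a potential well just deep enough to have a bound state. Under an explicit Fermi golden rule condition, we prove that every real-valued solution of finite energy scatters. The data need not be small, symmetric, or localized. The admissible potentials form an open set that includes square wells.
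\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long-time behavior of real-valued solutions to
\begin{equation}\label{kg}
\begin{cases}
\partial_t^2u-\Delta u+u+V(x)u+u^3=0,\\
\vec u(0)\in\HH:=H^1(\R^3)\times L^2(\R^3),
\end{cases}
\end{equation}
where $\vec u=(u,\partial_tu)$ and $V$ is real, bounded, and compactly supported. We write $H=-\Delta+V$. The flow preserves the \emph{energy}
\[
\int_{\R^3}\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac12(1+V)u^2+\tfrac14u^4\,dx.
\]
Our potentials satisfy $H+1\geq\frac12$, so solutions are global and bounded in $\HH$. We say $u$ \emph{scatters} if there are solutions $u_\pm$ to the free equation $(\partial_t^2-\Delta+1)u_\pm=0$ with
\[
\lim_{t\to\pm\infty}\|\vec u(t)-\vec u_\pm(t)\|_{\HH}=0.
\]
For $V=0$, every solution scatters, by work of Brenner \cite{Brenner} and Ginibre and Velo \cite{GV}.

Suppose instead that $H\phi=(\omega^2-1)\phi$ for some nonzero $\phi\in L^2$ and $0<\omega<1$. The linearized equation then has the periodic solution $\cos(\omega t)\phi(x)$. Sigal \cite{Sigal} showed that such solutions generically do not persist under nonlinear perturbations, because their higher harmonics resonate with the continuous spectrum. Soffer and Weinstein \cite{SW} proved that if there is one eigenvalue, $3\omega>1$, and a Fermi golden rule condition holds, then small, smooth, localized solutions decay. This effect is called \emph{radiation damping}. Bambusi and Cuccagna \cite{BC} treated small data in $\HH$ and several eigenvalues, for generic nonlinearities; see also \cite{KMM,LP}.

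These results are perturbative, and they leave open whether a large solution can remain trapped in the well. We show that this cannot happen when the bound state is shallow.

Fix $R>0$. We call a bounded radial function $V_*\leq0$ supported in $\{|x|\leq R\}$ a \emph{critical well} if there is a function $\psi$ with
\begin{equation}\label{psi}
\psi''=V_*\psi,\qquad\psi(0)=0,\qquad\psi>0\text{ on }(0,\infty),\qquad\psi=1\text{ on }[R,\infty).
\end{equation}
Thus $V_*$ has exactly the depth at which the first bound state appears. Let $e_*$ solve $e_*''=(V_*-8)e_*$ with $e_*(0)=0$ and $e_*'(0)=1$. Our Fermi golden rule condition is
\begin{equation}\label{fgr}
\Gamma:=\int_0^\infty\psi(r)^3e_*(r)\,\frac{dr}{r^2}\neq0.
\end{equation}
Finally, zero is \emph{regular} for $H$ if $Hf=0$ has no nonzero solution in $\dot H^1$, that is, if zero is neither an eigenvalue nor a resonance.

\begin{theorem}\label{T}
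Let $V_*$ be a critical well satisfying \eqref{fgr}. There exists $\eps_0>0$ with the following property. Let $V$ be real-valued and supported in $\{|x|\leq R\}$, with $\|V-V_*\|_{L^\infty}<\eps_0$. Suppose that $H$ has a negative eigenvalue or, more generally, that zero is regular for $H$.

Then every real-valued solution to \eqref{kg} scatters.
\end{theorem}

Neither $V$ nor $u$ is assumed radial, and $\eps_0$ does not depend on the energy. In particular, \eqref{kg} has no nonzero periodic or almost periodic solutions in $\HH$. We are not aware of an earlier large data scattering theorem for \eqref{kg} for an explicit class of potentials with a bound state.

The proof rests on a virial weight built from $\psi$. It shows that, on average in time, any solution is locally close to a multiple $A(t)\psi(r)/r$ of the zero-energy resonance, with an error that is small \emph{relative to $A$}. The amplitude $A$ then oscillates at frequency nearly $1$, so $u^3$ emits radiation at frequency $3$. The energy available for this is finite. Since the resulting inequality is homogeneous in $A$, it forces the mean of $A^2$ to vanish. As in Dodson and Murphy \cite{DM}, we then pass from time-averaged local decay to scattering through a perturbative criterion.

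\begin{remark}
Condition \eqref{fgr} holds for every critical well after a suitable dilation, and it can be checked by hand for a square well (Lemma~\ref{examples}). For instance, Theorem~\ref{T} applies to
\[
V=-\mu\,\mathbf 1_{\{|x|<\pi\sqrt{3/32}\}},\qquad\tfrac83<\mu<\tfrac83+\eps_0,
\]
which has exactly one bound state.
\end{remark}

\begin{remark}
The theorem fails for complex solutions with nonlinearity $|u|^2u$, since standing waves bifurcate from the eigenvalue \cite{RW}. Our argument does not reach deep wells or wells with several bound states. When zero is a resonance of $H$, it gives Proposition~\ref{evac} but not scattering.
\end{remark}

\begin{remark}
Large solutions have been studied in several related models. Komech and Komech \cite{KK} used the radiation of higher harmonics to prove global attraction when the nonlinearity is concentrated at a point. Tao \cite{Tao2} used virial identities to construct a global attractor for the radial defocusing NLS with a potential in high dimensions. Jia, Liu, and Xu \cite{JLX} treated the radial energy-critical wave equation with a potential, where there is no mass gap.
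\end{remark}

\section{Preliminaries}
Throughout, $V$ is real and supported in $\{|x|\leq R\}$, and $\eps:=\|V-V_*\|_{L^\infty}$ is sufficiently small. Implicit constants may depend on $V_*$ and $R$. Unless we say otherwise, they do not depend on $V$ or on the solution. We set $r=|x|$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $B_\Lambda=\{|x|<\Lambda\}$.

\subsection{Spectral analysis}
By \eqref{psi}, $\psi$ is concave and nondecreasing. The function $\varphi(x):=\psi(r)/r$ is positive and Lipschitz on $\R^3$, and it solves $(-\Delta+V_*)\varphi=0$. Hence we have the classical ground state representation
\begin{equation}\label{gsr}
\int|\nabla f|^2+V_*f^2\,dx=\int\varphi^2|\nabla(f/\varphi)|^2\,dx\qquad\text{for }f\in\dot H^1.
\end{equation}

For $\lambda\in[2,4]$ and $k=\sqrt{\lambda^2-1}$, let $\Phi_\lambda$ solve the Lippmann--Schwinger equation
\begin{equation}\label{ls}
\Phi_\lambda(x)=\frac{\sin k|x|}{|x|}-\int\frac{e^{ik|x-y|}}{4\pi|x-y|}V(y)\Phi_\lambda(y)\,dy.
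\end{equation}
On $C(\overline{B_R})$ this is a Fredholm equation, uniquely solvable because $H$ has no positive eigenvalues (see \cite{Agmon}). The operator involved is smooth in $\lambda$ and continuous in $V$. Thus $\Phi_\lambda$ depends continuously on $(\lambda,V)$, and its $\lambda$-derivatives are bounded on each ball, uniformly for small $\eps$. We also have $(H+1)\Phi_\lambda=\lambda^2\Phi_\lambda$ and $|\Phi_\lambda|\lesssim\langle x\rangle^{-1}$.

\begin{lemma}[Spectrum]\label{spectrum}
We have $H\geq-\eps$ and $|\int\varphi^3\Phi_3\,dx|\gtrsim1$. Suppose $H$ has a negative eigenvalue $\omega^2-1$. Then it is simple, there is no other, and zero is regular. The eigenfunction $\phi$ is bounded, decays exponentially, and satisfies $\int\phi^3\Phi_{3\omega}\,dx\neq0$.
\end{lemma}

\begin{proof}
The lower bound on $H$ follows from \eqref{gsr}. On $\dot H^1$, the quadratic form of $H$ is represented by $1+K_V$, where $K_V=(-\Delta)^{-1}V$ is compact, self-adjoint, and continuous in $V$. By \eqref{gsr}, $1+K_{V_*}$ is non-negative with kernel spanned by $\varphi$. So $1+K_V$ has one simple eigenvalue near zero, and the rest of its spectrum is positive. If $H$ has a negative eigenvalue, that eigenvalue of $1+K_V$ is negative. The form then has index one and trivial kernel, as claimed.

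For $V=V_*$, the function $\Phi_3$ is radial, bounded, and nonzero, and hence a nonzero multiple of $e_*/r$. Then $\int\varphi^3\Phi_3\neq0$ by \eqref{fgr}. The bound for small $\eps$ follows by dominated convergence.

Finally, normalize $\|\phi\|_{L^2(B_R)}=1$. The equation $\phi=-(-\Delta+1-\omega^2)^{-1}V\phi$ gives exponential decay, as well as $|\phi|\lesssim\langle x\rangle^{-1}$ and $\|\nabla\phi\|_{L^2}\lesssim1$. Along any sequence of such potentials with $\eps\to0$, we have $\omega\to1$. A subsequence of the eigenfunctions converges in $L^2_{\rm loc}$ and almost everywhere to a nonzero element of $\ker(1+K_{V_*})$. By dominated convergence, $\int\phi^3\Phi_{3\omega}$ has a nonzero limit along this subsequence. This proves the last claim.
\end{proof}

We measure radiation at frequency $3$ by testing against one linear wave. Fix $\chi\in C_c^\infty((2,4))$ equal to $1$ on $[\frac52,\frac72]$, and set
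\[
\zeta(t,x)=\int\chi(\lambda)e^{-i\lambda t}\Phi_\lambda(x)\,d\lambda.
\]

\begin{lemma}[Test wave]\label{test}
The function $\zeta$ is a finite-energy solution to $\zeta_{tt}+(H+1)\zeta=0$. It satisfies
\begin{equation}\label{decay}
|\zeta(t,x)|\lesssim(1+|t|+r)^{-\frac32},\qquad|\zeta(t,x)|\lesssim_j\langle t\rangle^{-j}\quad\text{if }|t|\geq2r,
\end{equation}
for every $j$, and
\begin{equation}\label{bessel}
\Bigl\|\int f\,\zeta(t)\,dx\Bigr\|_{L_t^2(\R)}+\Bigl\|\int f\,\zeta_t(t)\,dx\Bigr\|_{L_t^2(\R)}\lesssim\|f\|_{L^2}.
\end{equation}
For $\alpha\in\mathbb C$ and $\frac56\leq\nu\leq1$,
\begin{equation}\label{third}
\int_\R\bigl(\Re\,\alpha e^{i\nu t}\bigr)^3\zeta(t,x)\,dt=\tfrac\pi4\alpha^3\Phi_{3\nu}(x).
\end{equation}
\end{lemma}

\begin{proof}
For $r\leq8R$, we obtain \eqref{decay} by integrating by parts in $\lambda$. For $r>8R$, \eqref{ls} expresses $\zeta$ as a superposition, over $y\in\overline{B_R}$, of integrals
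\[
\rho^{-1}\int e^{i(\pm k\rho-\lambda t)}c(\lambda)\,d\lambda,\qquad\rho=|x-y|\in[\tfrac78r,\tfrac98r],
\]
with $c$ bounded in $C_c^\infty((2,4))$. Here $1\leq k'(\lambda)\leq2/\sqrt3$ and $|k''(\lambda)|\gtrsim1$. Van der Corput's lemma gives the bound $r^{-3/2}$. If $|t|\geq2r$, the derivative of the phase has size at least $|t|/3$, which gives rapid decay. Similarly, $\zeta$ and its time derivatives decay rapidly in $x$ for $t$ in a bounded set. Together with the equation for $\Phi_\lambda$, this proves the first claim.

For fixed $y$, the integral $\int f(x)e^{\pm ik|x-y|}|x-y|^{-1}\,dx$ is the Fourier transform in $\rho=|x-y|$ of a function with $L^2$-norm $\lesssim\|f\|_{L^2}$. By \eqref{ls}, $\int f\Phi_\lambda\,dx$ therefore has norm $\lesssim\|f\|_{L^2}$ in $L_\lambda^2(2,4)$. Plancherel in $t$ gives \eqref{bessel}. For \eqref{third}, expand the cube and use $\int e^{i\lambda t}\zeta\,dt=2\pi\chi(\lambda)\Phi_\lambda$.
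\end{proof}

\subsection{Local theory and a scattering criterion}
The map $u\mapsto u^3$ is locally Lipschitz from $H^1$ to $L^2$, and the energy controls the $\HH$-norm. Thus \eqref{kg} has a unique global solution, with $\vec u\in C(\R;\HH)$ bounded. Regularity in $H^2\times H^1$ persists, so the identities below may be justified by approximation.

Given a solution $u$ and an interval $I\subset\R$, define
\[
\RR_I(\tau)=\int_I\int u(t,x)^3\zeta(t-\tau,x)\,dx\,dt.
\]
The integral converges absolutely by \eqref{decay}.

\begin{lemma}[Finite radiation]\label{flux}
For every interval $I$, we have $\|\RR_I\|_{L^2(\R)}\lesssim\|\vec u\|_{L_t^\infty\HH}$.
\end{lemma}

\begin{proof}
The equations for $u$ and $\zeta$ give
\[
\frac{d}{dt}\int u_t\,\zeta(t-\tau)-u\,\zeta_t(t-\tau)\,dx=-\int u^3\zeta(t-\tau)\,dx.
\]
For bounded $I$, integrate and apply \eqref{bessel} at the endpoints. For unbounded $I$, use Fatou's lemma.
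\end{proof}

We next record the linear estimates that we need. Suppose zero is regular. Let $P_c$ be the projection onto the continuous spectrum of $H$, and let $B=\sqrt{H+1}$. Then
\begin{align}
\|e^{itB}P_cf\|_{L_t^{5/2}L_x^{20/3}(\R\times\R^3)}&\lesssim_V\|f\|_{H^1},\label{str}\\
\|\langle x\rangle^{-2}e^{itB}P_cf\|_{L_{t,x}^2(\R\times\R^3)}&\lesssim_V\|f\|_{L^2}.\label{kato}
\end{align}
For $V=0$, \eqref{str} is a standard Strichartz estimate \cite{GV}. It transfers to $H$ because the wave operators are bounded on every $L^p(\R^3)$ \cite{Yajima}. Estimate \eqref{kato} follows by Kato's theory \cite{Kato} from the limiting absorption bound \cite{Agmon,JK}
\[
\|\langle x\rangle^{-2}(H-\mu\pm i0)^{-1}\langle x\rangle^{-2}\|_{L^2\to L^2}\lesssim_V\langle\mu\rangle^{-1/2},\qquad\mu\geq0.
\]

Suppose $\eta=P_c\eta$ solves $\eta_{tt}+B^2\eta=P_c(F_1+F_2)$ on an interval starting at $T$. Duality and the Christ--Kiselev lemma \cite{CK} give
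\begin{equation}\label{inhom}
\|\eta\|_{L_t^{5/2}L_x^{20/3}}\lesssim_V\|\vec\eta(T)\|_{\HH}+\|F_1\|_{L_t^1L_x^2}+\|\langle x\rangle^2F_2\|_{L_{t,x}^2}.
\end{equation}
If the right side is finite on $[T,\infty)$, then $\eta$ scatters forward in time. Indeed, by the dual of \eqref{kato}, $\eta$ approaches a solution $\eta_+=P_c\eta_+$ of the homogeneous equation in $\HH$. By \eqref{kato}, $\langle x\rangle^2V\eta_+\in L_{t,x}^2$. The dual estimate for $V=0$ then shows that $\eta_+$ approaches a free solution.

The next lemma adapts the damping mechanism of \cite{SW,BC} to solutions of large energy.

\begin{lemma}[Scattering criterion]\label{criterion}
Suppose zero is regular, and let $E>0$. There exists $\delta=\delta(E,V)>0$ such that any solution to \eqref{kg} with
\[
\|\vec u\|_{L_t^\infty\HH}\leq E\qquad\text{and}\qquad\sup_{t\geq T}\|u(t)\|_{L^4}\leq\delta\quad\text{for some }T
\]
scatters forward in time.
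\end{lemma}

\begin{proof}
In this proof, constants may depend on $E$ and $V$. Suppose $H$ has an eigenfunction $\phi$, now normalized in $L^2$. Write $u=\xi(t)\phi+\eta$ with $\eta=P_cu$, and set $z=\xi-i\xi'/\omega$. If there is no eigenfunction, take $\xi=z=0$ and omit the estimate for $Z$ below. We have
\[
\xi''+\omega^2\xi=-\int u^3\phi\,dx,\qquad z'-i\omega z=\frac i\omega\int u^3\phi\,dx.
\]
On $[T,\infty)$ we have $|\xi|+|\xi''|+\|\eta\|_{L^4}\lesssim\delta$, and hence $|z|\lesssim\delta$ by Taylor's formula.

With all norms over $I=[T,T']$, let
\[
Z=\|z\|_{L_t^6}^3,\qquad Y=\|\eta\|_{L_t^{5/2}L_x^{20/3}},\qquad y=\|\eta\|_{L_t^3L_x^6}.
\]
Interpolation with $L_t^\infty L_x^4$ and $L_t^\infty L_x^6$, respectively, gives
\begin{equation}\label{interp}
y\lesssim\delta^{1/6}Y^{5/6},\qquad\|\eta\|_{L_{t,x}^6}\lesssim y^{1/2}.
\end{equation}
Write $u^3=\xi^3\phi^3+G+\eta^3$, where $G=3\xi^2\phi^2\eta+3\xi\phi\eta^2$. By H\"older's inequality,
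\[
\|\eta^3\|_{L_t^1L_x^2}=y^3,\qquad\|\langle x\rangle^2G\|_{L_{t,x}^2}\lesssim Z^{2/3}y^{1/2}+Z^{1/3}y.
\]
Thus \eqref{inhom} and Young's inequality yield
\begin{equation}\label{Y}
Y\lesssim1+Z+y^3.
\end{equation}

To bound $Z$, we insert the same decomposition into $\RR_I$ and take $L_\tau^2$-norms. By \eqref{bessel} and Minkowski's inequality, $\eta^3$ contributes $O(y^3)$. Since $\|\langle x\rangle^{-2}\zeta(t)\|_{L^2}\lesssim\langle t\rangle^{-3/2}$ is integrable, $G$ contributes $O(\|\langle x\rangle^2G\|_{L_{t,x}^2})$.

The remaining term is $\int_I\xi(t)^3\kappa(t-\tau)\,dt$, where $\kappa(t)=\int\phi^3\zeta(t)\,dx$ decays rapidly by \eqref{decay}. For $t,\tau\in I$, the equation for $z$ gives
\[
\Bigl|\xi(t)^3-\bigl(\Re\,z(\tau)e^{i\omega(t-\tau)}\bigr)^3\Bigr|\lesssim\delta^2\Bigl|\int_\tau^t\|u(s)\|_{L^6}^3\,ds\Bigr|.
\]
Let $\gamma=\frac\pi4\int\phi^3\Phi_{3\omega}\,dx$. By \eqref{third}, for $\tau\in I$,
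\begin{multline*}
\Bigl|\int_I\xi(t)^3\kappa(t-\tau)\,dt-\gamma z(\tau)^3\Bigr|\\
\lesssim\delta^3\langle\operatorname{dist}(\tau,\partial I)\rangle^{-1}+\delta^2\int_I\langle s-\tau\rangle^{-2}\|u(s)\|_{L^6}^3\,ds.
\end{multline*}
As $\gamma\neq0$, Lemma~\ref{flux} now implies
\[
Z\lesssim1+\delta^2(Z+y^{3/2})+Z^{2/3}y^{1/2}+Z^{1/3}y+y^3.
\]
For small $\delta$, this gives $Z\lesssim1+y^3$. By \eqref{Y} and \eqref{interp}, we obtain $Y\lesssim1+\delta^{1/2}Y^{5/2}$. Continuity in $T'$ bounds $Y$, $y$, and $Z$ on all of $[T,\infty)$. Hence $\eta$ scatters. Moreover $z(t)\to0$, since $z\in L^6$ and $z'$ is bounded.
\end{proof}

We will also use that limits of a solution at late times receive no incoming radiation. As in Tao \cite{Tao1}, this comes from the integrability of the decay rate $t^{-3/2}$.

\begin{lemma}[Limits at late times]\label{limits}
Let $u$ solve \eqref{kg}, let $s_n\to\infty$, and suppose that either $x_n\equiv0$ or $|x_n|\to\infty$. Along a subsequence,
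\[
\vec u(s_n+t,\cdot+x_n)\rightharpoonup\vec v(t)\quad\text{in }\HH\text{ for every }t\in\R,
\]
where $v$ solves \eqref{kg} with potential $V$ in the first case and potential $0$ in the second. If $v$ scatters backward in time, then $v=0$.
\end{lemma}

\begin{proof}
Let $u_n$ denote the translates. The Arzel\`a--Ascoli and Rellich theorems give a limit with $\vec v\in L_t^\infty\HH$ that solves the stated equation in distributions. Since $v^3\in L_t^\infty L_x^2$, it is the strong solution.

Let $f$ be a free solution with Schwartz data, so that $\|\vec f(t)\|_{L^\infty}\lesssim_f\langle t\rangle^{-3/2}$. Set $\Omega_n(t)=\int f\,\partial_tu_n-u_n\,\partial_tf\,dx$. Since $Vu+u^3$ is bounded in $L_x^1$, we have $|\Omega_n'(t)|\lesssim_{u,f}\langle t\rangle^{-3/2}$. Approximating $\vec u(0)$ in $L^2\times L^2$ by integrable functions shows that $\Omega_n(-s_n)\to0$. Therefore
\[
\Bigl|\int f\,\partial_tv-v\,\partial_tf\,dx\Bigr|\lesssim_{u,f}|t|^{-1/2}\qquad\text{for }t<0.
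\]
If $v$ approaches the free solution $v_-$ as $t\to-\infty$, then the conserved quantity $\int f\,\partial_tv_--v_-\,\partial_tf\,dx$ vanishes for every $f$. Thus $v_-=0$, and so $v$ has zero energy.
\end{proof}

\subsection{Examples}
We verify that \eqref{fgr} can be satisfied.

\begin{lemma}\label{examples}
If $V_*$ is a critical well, then the critical well $\mu^2V_*(\mu x)$ satisfies \eqref{fgr} for all large $\mu$. Moreover, $-\frac83\mathbf 1_{B_R}$ with $R=\pi\sqrt{3/32}$ is a critical well satisfying \eqref{fgr}.
\end{lemma}

\begin{proof}
For the dilated well, $\Gamma$ is a positive multiple of $\int_0^\infty\psi^3f_k\,r^{-2}\,dr$. Here $k=\sqrt8/\mu$, and $f_k''=(V_*-k^2)f_k$ with the same data at $r=0$ as $\psi$. As $k\to0$, we have $f_k\to\psi$ pointwise. Since $f_k'(R)=O(k^2)$, the $f_k$ are uniformly bounded. The integral thus tends to $\int\psi^4r^{-2}\,dr>0$.

For the square well, put $r=Rs$ and $k=\sqrt8R=\frac{\sqrt3}2\pi$. Then $\psi=\sin\frac{\pi s}2$ for $s\leq1$, and $\Gamma$ is a positive multiple of
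\[
\int_0^1\sin^3\bigl(\tfrac{\pi s}2\bigr)\sin(\pi s)\,\frac{ds}{s^2}-\frac\pi k\int_0^\infty\frac{\sin ks}{(1+s)^2}\,ds.
\]
As $\sin\frac{\pi s}2>s$ on $(0,1)$, the first term exceeds $\int_0^1\sin\frac{\pi s}2\sin\pi s\,ds=\frac4{3\pi}$. Three integrations by parts give
\[
\int_0^\infty\frac{\sin ks}{(1+s)^2}\,ds=\frac1k-\frac{24}{k^3}\int_0^\infty\frac{1-\cos ks}{(1+s)^5}\,ds\leq\frac1k.
\]
So the subtracted term is at most $\pi/k^2=\frac4{3\pi}$, and $\Gamma>0$.
\end{proof}

\section{Proof of Theorem~\ref{T}}
Fix a real-valued solution $u$ to \eqref{kg}, and let $E=\|\vec u\|_{L_t^\infty\HH}$. Define
\[
e=u_t^2+|\nabla u|^2+u^2+\tfrac12u^4,\qquad\EE_\Lambda(t)=\int_{B_\Lambda}e(t,x)\,dx.
\]
The main step is to show that the well is nearly empty on long time intervals. This does not require zero to be regular.

\begin{proposition}[Energy evacuation]\label{evac}
If $\eps$ is sufficiently small, independently of $u$, then there exist $t_n\to\infty$ such that
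\[
\lim_{n\to\infty}\ \sup_{|t-t_n|\leq n}\EE_n(t)=0.
\]
\end{proposition}

We first deduce the theorem. By time reversal, it is enough to treat $t\to+\infty$.

\begin{proof}[Proof of Theorem~\ref{T}]
Take $\delta$ from Lemma~\ref{criterion}, and suppose $u$ does not scatter forward in time. Then
\[
s_n:=\min\{t\geq t_n:\|u(t)\|_{L^4}\geq\delta\}
\]
is finite for every $n$. Summing the Sobolev inequality over unit balls gives
\[
\|f\|_{L^4}^4\lesssim\|f\|_{H^1}^2\sup_{y\in\R^3}\|f\|_{L^4(y+B_1)}^2.
\]
So there are $c>0$ and points $x_n$ with $\|u(s_n)\|_{L^4(x_n+B_1)}\geq c$.

Suppose $|x_n|\to\infty$ along a subsequence. The limit $v$ from Lemma~\ref{limits} is nonzero by Rellich's theorem, and it solves the equation without potential. It scatters by \cite{Brenner,GV}, contradicting Lemma~\ref{limits}.

Thus $x_n$ is bounded. Proposition~\ref{evac} then forces $s_n>t_n+n$ for large $n$. We apply Lemma~\ref{limits} with no spatial translation and obtain a nonzero solution $v$ to \eqref{kg} with $\|\vec v\|_{L_t^\infty\HH}\leq E$. By the definition of $s_n$, we have $\|v(t)\|_{L^4}\leq\delta$ for all $t\leq0$. Lemma~\ref{criterion} shows that $v$ scatters backward in time, again contradicting Lemma~\ref{limits}.
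\end{proof}

We turn to Proposition~\ref{evac}. For a bounded continuous function $F:\R\to\R$, write
\[
\M[F]=\limsup_{T\to\infty}\frac1T\int_0^TF(t)\,dt.
\]
This upper mean is monotone and subadditive, and it obeys H\"older's inequality. It is unchanged if we add to $F$ the derivative of a bounded function, or replace $F$ by a moving average of fixed length.

We call a weight $a:[0,\infty)\to\R$ \emph{admissible at radius} $\Lambda\geq R$ if $a(0)=0$, and $a'$ is non-negative, Lipschitz, and constant on $[\Lambda,\infty)$. With $w=ru$ and $\slashed\nabla$ the angular gradient, define
\begin{align*}
Q_{a,\Lambda}(t)={}&\int_{S^2}\int_0^\Lambda a'w_r^2+\tfrac12a''ww_r+Vw\bigl(aw_r+\tfrac12a'w\bigr)\,dr\,d\sigma\\
&+\int_{B_\Lambda}\frac ar|\slashed\nabla u|^2+\frac14\Bigl(a'+\frac{2a}r\Bigr)u^4\,dx.
\end{align*}

\begin{lemma}[Averaged virial/Morawetz inequality]\label{virial}
If $a$ is admissible at radius $\Lambda$, then $\M[Q_{a,\Lambda}]\leq0$.
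\end{lemma}

\begin{proof}
We pass from the virial weight to a Morawetz weight at large radii, as in \cite{OT,DM}. Let $0\leq\theta\leq1$ be smooth, equal to $1$ on $[0,1]$, and supported in $[0,2]$. For $L>\Lambda$, define $a_L$ by $a_L(0)=0$ and $a_L'=a'\theta(r/L)$. Multiplying \eqref{kg} by $r^{-1}(a_Lw_r+\frac12a_L'w)$ and integrating by parts gives
\[
-\frac d{dt}\int_{S^2}\int_0^\infty w_t\bigl(a_Lw_r+\tfrac12a_L'w\bigr)\,dr\,d\sigma=Q_{a_L,\infty}(t).
\]
The integral on the left is bounded in $t$ by Hardy's inequality. In the region $r>\Lambda$ we have $V=0$, and all terms on the right are non-negative except
\[
\iint_{r>\Lambda}\tfrac12a_L''ww_r\,dr\,d\sigma=-\tfrac14\iint_{r>\Lambda}a_L'''w^2\,dr\,d\sigma=O_{a,E}(L^{-2}).
\]
Hence $\M[Q_{a,\Lambda}]\leq C_{a,E}L^{-2}$. Now let $L\to\infty$.
\end{proof}

Let $R_1=R+1$, and fix a real $b\in C_c^\infty(\{R<|x|<R_1\})$ with $\int b\varphi\,dx=1$. For $\Lambda\geq R_1$, set
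\[
A(t)=\int ub\,dx,\qquad m=\M[A^2],\qquad D_\Lambda(t)=\int_{B_\Lambda}\varphi^2|\nabla(u/\varphi)|^2+u^4\,dx.
\]
The Poincar\'e inequality for $u/\varphi$ gives
\begin{equation}\label{poincare}
\|u-A\varphi\|_{H^1(B_\Lambda)}^2\lesssim_\Lambda D_\Lambda.
\end{equation}
Our goal is to show $m=0$. A first choice of weight shows that $u$ is locally close to $A\varphi$.

\begin{lemma}[Near field]\label{near}
For $\Lambda\geq R_1$, we have $\M[D_\Lambda]\lesssim\eps m$.
\end{lemma}

\begin{proof}
Let
\[
a(r)=\frac1{\psi(r)^2}\int_0^r\psi(s)^2\,ds,\qquad h=\frac{\psi'}\psi.
\]
Then $a'=1-2ah$ and $h'=V_*-h^2$. Since $\psi'$ is non-negative and nonincreasing,
\[
0\leq ah\leq\psi^{-3}\int_0^r\psi^2\psi'\,ds=\tfrac13.
\]
Thus $a'$ and $a/r$ take values in $[\frac13,1]$, and $a'=1$ for $r\geq R$. Moreover $\frac12a''=h(3ah-1)-aV_*$ is bounded, because $h=O(r^{-1})$ and $3ah=1+O(r^2)$ near zero. So $a$ is admissible. The equations for $a$ and $h$ give the pointwise identity
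\[
a'w_r^2+\tfrac12a''ww_r+V_*w\bigl(aw_r+\tfrac12a'w\bigr)=a'(w_r-hw)^2+\tfrac12\partial_r\bigl[h(1-ah)w^2\bigr].
\]
The last term integrates to zero, since $h(\Lambda)=0$ and $\int_{S^2}w^2\,d\sigma=o(r)$ as $r\to0$. Noting that $w_r-hw=r\varphi\,\partial_r(u/\varphi)$, we obtain
\[
Q_{a,\Lambda}\geq\tfrac14D_\Lambda-C\eps\|u\|_{H^1(B_R)}^2\geq\tfrac14D_\Lambda-C'\eps(A^2+D_{R_1}),
\]
where we used \eqref{poincare}. Since $D_{R_1}\leq D_\Lambda$ and $\eps$ is small, the claim follows from Lemma~\ref{virial}.
\end{proof}

A second choice of weight shows that, on average, $u$ decays like $\sqrt m/r$. For $\Lambda\geq4R_1$, set
\[
P_\Lambda(\tau)=\frac1\Lambda\sup_{|t-\tau|\leq\Lambda}\EE_\Lambda(t)+\int_{|t-\tau|\leq\Lambda}\|u(t)\|_{L^6(B_\Lambda\setminus B_{\Lambda/4})}^2\,dt.
\]

\begin{lemma}[Far field]\label{far}
We have $\M[P_\Lambda]\lesssim m$, uniformly for $\Lambda\geq4R_1$.
\end{lemma}

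\begin{proof}
By Lemma~\ref{near} and \eqref{poincare},
\begin{equation}\label{core}
\M\Bigl[\int_{B_{R_1}}u^2+|\nabla u|^2+u^4\,dx\Bigr]\lesssim m.
\end{equation}
For $\Lambda\geq R_1$, let $a\in C^2$ vanish on $[0,R]$ and satisfy
\[
a'''=\mathbf 1_{[R,R_1]}-\Lambda^{-1}\mathbf 1_{[\Lambda,2\Lambda]}.
\]
Then $a''\geq0$ is supported in $[R,2\Lambda]$, so $a$ is admissible at radius $2\Lambda$. On $[\Lambda,2\Lambda]$ we have $a'\gtrsim\Lambda$ and $a/r\gtrsim\Lambda$. In $Q_{a,2\Lambda}$, the term with $V$ vanishes, and the term with $a''$ equals $-\frac14\int a'''u^2\,dx$. Using $ru_r=w_r-w/r$, Lemma~\ref{virial} and \eqref{core} give
\begin{equation}\label{shell}
\M\Bigl[\int_{B_{2\Lambda}\setminus B_\Lambda}\Lambda^{-1}u^2+\Lambda|\nabla u|^2+\Lambda u^4\,dx\Bigr]\lesssim m.
\end{equation}
With the scaled Sobolev inequality on an annulus, this bounds the mean of the second term in $P_\Lambda$.

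For the first term, let $\theta_\Lambda=\theta(r/\Lambda)$. Then
\[
\frac d{dt}\int\theta_\Lambda uu_t\,dx=\int\theta_\Lambda\bigl[u_t^2-|\nabla u|^2-(1+V)u^2-u^4\bigr]+\tfrac12u^2\Delta\theta_\Lambda\,dx.
\]
Combining this with \eqref{core} and a dyadic sum of \eqref{shell}, we find $\M[\EE_\Lambda]\lesssim\Lambda m$ for $\Lambda\geq R_1$. Finally, $\partial_te=2\nabla\cdot(u_t\nabla u)-2Vuu_t$. Testing against $\theta_\Lambda$ gives
\[
\sup_{|t-\tau|\leq\Lambda}\EE_\Lambda(t)\lesssim\int_{|t-\tau|\leq\Lambda}\Lambda^{-1}\EE_{2\Lambda}(t)+\EE_{R_1}(t)\,dt,
\]
and the right side has upper mean $\lesssim\Lambda m$.
\end{proof}

So far we have not used \eqref{fgr}. We now combine it with the finiteness of the radiation.

\begin{proof}[Proof of Proposition~\ref{evac}]
Let $N\geq4R_1$ be large, to be fixed below. For $\tau\in\R$, set
\begin{gather*}
\alpha=A(\tau)-iA'(\tau),\qquad A_0(t)=\Re\,\alpha e^{i(t-\tau)},\qquad U=A_0\varphi,\\
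d(\tau)=\int_{|t-\tau|\leq N}D_N(t)\,dt.
\end{gather*}
By \eqref{decay}, $\varphi^3\zeta$ is integrable on $\R\times\R^3$. By \eqref{third} and Lemma~\ref{spectrum},
\begin{equation}\label{model}
|\alpha|^3\lesssim\Bigl|\iint U^3\zeta(t-\tau)\,dx\,dt\Bigr|.
\end{equation}
We compare the right side with $\RR_\R(\tau)$, treating separately the regions
\[
\mathcal B=\{\max(|t-\tau|,r)\leq N\},\qquad\mathcal S_\Lambda=\{\tfrac\Lambda2<\max(|t-\tau|,r)\leq\Lambda\},
\]
where $\Lambda=2N,4N,\dots$. For $N$ large, the contribution of $U^3$ outside $\mathcal B$ can be absorbed into the left side of \eqref{model}.

First consider
\[
J_\Lambda(\tau)=\iint_{\mathcal S_\Lambda}|u|^3|\zeta(t-\tau)|\,dx\,dt.
\]
Where $r\geq\Lambda/4$, we use $|\zeta|\lesssim\Lambda^{-3/2}$ and $\|u\|_{L^3}^3\leq\|u\|_{L^2}^{3/2}\|u\|_{L^6}^{3/2}$, followed by H\"older's inequality in time. Where $r<\Lambda/4$, we have $|t-\tau|>\Lambda/2>2r$, so $|\zeta|\lesssim\Lambda^{-3}$, and we use $\|u\|_{L^3(B_\Lambda)}^2\lesssim\EE_\Lambda$. This gives
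\[
J_\Lambda\lesssim\Lambda^{-\frac32}(\Lambda P_\Lambda)^{\frac34}\Lambda^{\frac14}P_\Lambda^{\frac34}+\Lambda^{-2}(\Lambda P_\Lambda)^{\frac32}\lesssim\Lambda^{-\frac12}P_\Lambda^{\frac32}.
\]
We also have $J_\Lambda\lesssim E^3\Lambda^{-1/2}$, so the series $\sum_\Lambda J_\Lambda^{2/3}$ converges uniformly in $\tau$. We may therefore apply Lemma~\ref{far} term by term to get
\begin{equation}\label{tail}
\M\Bigl[\sum_\Lambda J_\Lambda^{2/3}\Bigr]\lesssim N^{-1/3}m.
\end{equation}

Next consider $\mathcal B$, and suppose that $d(\tau)\leq1$. On the support of $b$ we have $V=0$ and $\Delta\varphi=0$. Hence
\[
A''+A=\int(u-A\varphi)\Delta b-u^3b\,dx=O\bigl(D_N^{1/2}+D_N^{3/4}\bigr).
\]
Since $A_0''+A_0=0$ and $A_0$ has the same data as $A$ at $t=\tau$, Duhamel's formula gives
\begin{equation}\label{ode}
\sup_{|t-\tau|\leq N}|A(t)-A_0(t)|\lesssim_Nd^{1/2}.
\end{equation}
Together with \eqref{poincare}, this yields $\int_{|t-\tau|\leq N}\|u-U\|_{L^2(B_N)}\,dt\lesssim_Nd^{1/2}$. For $|t-\tau|\leq N$, we also have
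\[
\|u(t)\|_{L^4(B_N)}^2+\|U(t)\|_{L^4(B_N)}^2\lesssim_NP_N(\tau),
\]
by Sobolev embedding and the bound $|\alpha|^2\lesssim\EE_{R_1}(\tau)$. Consequently,
\[
\iint_{\mathcal B}|u^3-U^3||\zeta(t-\tau)|\,dx\,dt\lesssim_NP_N\,d^{1/2}.
\]
Returning to \eqref{model}, we find
\[
|\alpha|^3\leq C|\RR_\R(\tau)|+C\sum_\Lambda J_\Lambda+C_NP_N\,d^{1/2}.
\]
We raise this to the power $\frac23$ and use \eqref{ode} to obtain
\begin{equation}\label{key}
\int_\tau^{\tau+1}A(t)^2\,dt\leq C|\RR_\R(\tau)|^{2/3}+C\sum_\Lambda J_\Lambda^{2/3}+C_NP_N^{2/3}d^{1/3}+C_Nd.
\end{equation}

Estimate \eqref{key} also holds when $d(\tau)>1$. Indeed, the quartic term in $D_N$ gives $A^2\lesssim D_N^{1/2}$, so the left side is $\lesssim d^{1/2}\leq d$. Thus \eqref{key} holds for all $\tau$, with constants independent of $u$ and $V$.

We now take upper means. Lemma~\ref{flux} gives $\M[|\RR_\R|^{2/3}]=0$, and Lemma~\ref{near} gives $\M[d]\lesssim N\eps m$. Using \eqref{tail}, Lemma~\ref{far}, and H\"older's inequality, we arrive at
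\[
m\leq\bigl(CN^{-1/3}+C_N\eps^{1/3}\bigr)m.
\]
Fix $N$ so that $CN^{-1/3}\leq\frac14$, and then take $\eps$ so small that $C_N\eps^{1/3}\leq\frac14$. Since $m$ is finite, $m=0$.

By Lemma~\ref{far}, $\M[P_n]=0$ for every $n\geq4R_1$. Choosing $t_n\geq n$ with $P_n(t_n)\leq n^{-2}$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{2} (1975), 151--218.
\bibitem{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. \textbf{133} (2011), 1421--1468.
\bibitem{Brenner} P. Brenner, \emph{On scattering and everywhere defined scattering operators for nonlinear Klein--Gordon equations}, J. Differential Equations \textbf{56} (1985), 310--344.
\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.
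\bibitem{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the ground state for the 3d radial focusing cubic NLS}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4859--4867.
\bibitem{GV} J. Ginibre and G. Velo, \emph{Time decay of finite energy solutions of the nonlinear Klein--Gordon and Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{43} (1985), 399--442.
\bibitem{JK} A. Jensen and T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. \textbf{46} (1979), 583--611.
\bibitem{JLX} H. Jia, B. Liu, and G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. \textbf{339} (2015), 353--384.
\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.
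\bibitem{KK} A. I. Komech and A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. \textbf{185} (2007), 105--142.
\bibitem{KMM} M. Kowalczyk, Y. Martel, and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. \textbf{30} (2017), 769--798.
\bibitem{LP} T. L\'eger and F. Pusateri, \emph{Internal modes and radiation damping for quadratic Klein--Gordon in 3D}, arXiv:2112.13163.
\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations \textbf{92} (1991), 317--330.
\bibitem{RW} H. A. Rose and M. I. Weinstein, \emph{On the bound states of the nonlinear Schr\"odinger equation with a linear potential}, Phys. D \textbf{30} (1988), 207--218.
\bibitem{Sigal} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations. I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. \textbf{153} (1993), 297--320.
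\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. \textbf{136} (1999), 9--74.
\bibitem{Tao1} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. \textbf{1} (2004), 1--48.
\bibitem{Tao2} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}, Dyn. Partial Differ. Equ. \textbf{5} (2008), 101--116.
\bibitem{Yajima} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan \textbf{47} (1995), 551--581.
\end{thebibliography}
\end{document}
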